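\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\title{Diffeomorphic 4-Dimensional Cobordisms\\ that Are Not 2-Equivalent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two handle decompositions of a 4-dimensional cobordism, with handles of index at most~2, are 2-equivalent if they are related by handle moves that never create a 3-handle. This is the relation imposed on the source category of a partially defined (3+1)-TQFT. We prove that it is strictly finer than diffeomorphism. The examples consist of a single 2-handle and end at the 3-sphere. Turned upside down, they give arbitrarily many knots with the same 0-trace, no two of which are related by handle slides and split 0-framed unknots. We also show that the number of 3-handles which must be present simultaneously, in order to pass between two decompositions without 3-handles, can be any prescribed positive integer. The obstruction is a degree attached to a family of ${\rm SU}(2)$-representations of the incoming boundary. The case of an empty incoming boundary is not settled.
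\end{abstract}

\section{Introduction}

Quantum invariants of 4-manifolds are often built one handle at a time. In the skein construction of Costantino, Geer, Ha\"ioun and Patureau-Mirand \cite{CGHP}, every finite unimodular ribbon tensor category supplies maps for three of the five handle indices, and the other two need further hypotheses on the category. Up to reversing the direction of cobordisms, the three indices are $0$, $1$ and $2$. The same three appear in the invariants of 4-dimensional 2-handlebodies of Bobtcheva--Messia \cite{BM} and of Beliakova--De Renzi \cite{BD}, and in the second step of Lurie's index filtration of the cobordism category \cite[Section~3.4]{Lu}.

Such a theory is invariant, by construction, under the handle moves that involve only these indices: isotopies of attaching maps, handle slides, and births and deaths of cancelling $0/1$ and $1/2$ pairs. The resulting relation is called \emph{2-equivalence} \cite{BP}. It implies diffeomorphism, and the introduction of \cite{CGHP} points out that the two relations need not agree. For cobordisms starting at the empty manifold, Gompf conjectured in 1991 that they differ \cite{Go}, and one purpose of the invariants above was to prove this. To our knowledge no example was known, for any incoming boundary. This paper answers the following question in the negative.
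\begin{center}
\it Are diffeomorphic $4$-dimensional cobordisms, built with handles\\ of index at most $2$, always $2$-equivalent?
\end{center}

\textbf{Main results.}
All manifolds are smooth and, unless otherwise stated, oriented. Two framed links in $S^3$ are \emph{stably equivalent} if they are related by handle slides and by adding or removing split 0-framed unknots \cite{GST,MSZ}.

\begin{theorem}\label{T:A}
For every $n\ge1$ there are a closed connected $3$-manifold $Y$ and cobordisms $W_0,\dots,W_n$ from $Y$ to $S^3$, each consisting of a single $2$-handle, with the following properties.
\begin{enumerate}\itemsep=0pt
\item[$1.$] The $W_j$ are all diffeomorphic, by diffeomorphisms which are the identity on $Y$.
\item[$2.$] No two of them are $2$-equivalent, even after reparametrizing $Y$.
\item[$3.$] Turned upside down and capped with a ball, $W_j$ is the $0$-trace of a knot $K_j\subset S^3$. These traces are diffeomorphic, and no two of the $0$-framed knots $K_j$ are stably equivalent.
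\end{enumerate}
\end{theorem}

Thus the functor from cobordisms modulo 2-equivalence to the usual cobordism category is not faithful. Read from $S^3$ to $Y$, the theorem gives a compact simply connected 4-manifold with two handle decompositions without 1-handles, such that every sequence of handle moves between them creates a 1-handle.

In these examples one 3-handle at a time is enough to pass between the $W_j$. In general there is no bound.

\begin{theorem}\label{T:B}
For every $m\ge0$ there is a cobordism between closed connected $3$-manifolds which has two handle decompositions, each consisting of $m+1$ handles of index $2$, with the following property. Every sequence of handle moves from one to the other, relative to the incoming boundary, passes through a decomposition with at least $m+1$ handles of index $3$. There is such a sequence which never has more than $m+1$.
\end{theorem}

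\textbf{The construction.}
Knots with diffeomorphic traces are usually obtained from one 1-handle and two 2-handles, either of which can cancel the 1-handle. Seen from the boundary $Y$ of the trace, the 1-handle is a 3-handle, so this identification of the traces is not a 2-equivalence. We show that it cannot in general be replaced by one. There are three steps.
\begin{description}\itemsep=0pt
\item[The clasp.] In the simplest such diagram the belt circles $a$ and $b$ of the two 2-handles satisfy $b=a[x,y]$ in $\pi_1(Y)$, where $x$ is conjugate to $a$ and $y$ is conjugate to $b$.
\item[The degree.] Consider a family of representations $\pi_1(Y)\to{\rm SU}(2)$ parametrized by a surface, none of which extends over the cobordism. We extend the family, up to homotopy, over a 3-manifold bounding the surface, and count the points at which the attaching circles have trivial holonomy. The count is invariant under 2-equivalence. For a suitable torus of representations, multiplication by $[x,y]$ changes it by~$2$.
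\item[The bands.] We complete the clasp to a Kirby diagram by ribbon bands, chosen so that the family of representations exists on the whole of $Y$.
\end{description}
For Theorem~\ref{T:B} the family is twisted by an ${\rm SO}(3)$-bundle $\xi$. Each 3-handle then multiplies the count by $w_3(\xi)$ instead of killing it.

\textbf{Earlier work.}
Different knots with the same trace go back to Akbulut \cite{Ak} and Lickorish \cite{Li}. The mechanism with two cancelling 2-handles is that of dualizable patterns and RGB links, see Brakes \cite{Br}, Miller--Piccirillo \cite{MP} and Piccirillo \cite{Pi}. That handle moves act on presentations by the moves of Andrews and Curtis \cite{AC} is classical, and Gompf, Scharlemann and Thompson \cite{GST} apply this to the meridians of a framed link. Degrees of word maps on compact Lie groups were introduced by Gerstenhaber and Rothaus \cite{GR}. The group used in Section~\ref{SS:torus} is the Wess--Zumino central extension of a group of maps, and we compute in it with the Polyakov--Wiegmann formula \cite{PW}. Realizing conjugacy relations by bands follows Johnson \cite{Jo}. Theorem~\ref{T:B} is an analogue of the theorem of Hass, Thompson and Thurston on stabilizations of Heegaard splittings \cite{HTT}, with an unrelated proof.

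\textbf{What is not proved.}
Our invariant needs a non-trivial fundamental group on the incoming boundary. It does not decide Gompf's conjecture for the empty boundary, the Andrews--Curtis conjecture, or the generalized Property~R conjecture. See Section~\ref{S:rel}.

\section{Algebraic setting}

\subsection{Presentations over a group}

We write $[x,y]=xyx^{-1}y^{-1}$. Let $\pi$ be a group and let $F_g$ be the free group on $z_1,\dots,z_g$. A \emph{presentation over $\pi$ of excess $d$} consists of an integer $g\ge0$ and \emph{relators} $r_1,\dots,r_{g+d}\in\pi*F_g$. It presents the group $(\pi*F_g)/\ncl{r_1,\dots,r_{g+d}}$. Two presentations are \emph{equivalent} if they are related by the following moves and their inverses.
\begin{enumerate}\itemsep=0pt
\item[(M1)] Reorder the relators, or replace $r_i$ by $r_i^{-1}$, by $r_ir_j$ with $j\ne i$, or by a conjugate in $\pi*F_g$.
\item[(M2)] Apply an automorphism of $\pi*F_g$ which is the identity on $\pi$.
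\item[(M3)] Add a generator $z_{g+1}$ together with the relator $z_{g+1}$.
\end{enumerate}
These moves preserve the excess, and they preserve the presented group together with the map from $\pi$ to it. When $g=0$ we denote a presentation by the list of its relators.

\subsection{The degree of a presentation}

Let $Q$ be a compact connected manifold of dimension $3d$ with non-empty boundary, not necessarily orientable. Let $\xi$ be an oriented Euclidean vector bundle of rank 3 on $Q$. Then $\R\oplus\xi$ is a bundle of quaternion algebras, and its unit sphere bundle $\GG\to Q$ is a bundle of groups with fibre ${\rm SU}(2)$.

\begin{definition}
Let $\cG=\cG(Q,\xi)$ be the group of homotopy classes, relative to $\partial Q$, of continuous sections of $\GG$, with the pointwise product.
\end{definition}

An element $a\in\cG$ has a well-defined boundary value $\partial a$, which is a section over $\partial Q$. So a homomorphism $\rho\colon\pi\to\cG$ gives an honest representation $\rho_p\colon\pi\to\GG_p$ for every $p\in\partial Q$. A presentation over $\pi$ is \emph{$\rho$-admissible} if no $\rho_p$ factors through the presented group. This property is preserved by equivalence.

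Fix a $\rho$-admissible presentation of excess $d$. Let $E$ be the total space of the $g$-fold fibre product $\GG^g\to Q$. It is a compact manifold of dimension $3(g+d)$. Let $\cG_g$ be the group of homotopy classes, relative to $\partial E$, of sections of the pull-back of $\GG$ to $E$. There is a homomorphism
\[
\rho_g\colon\ \pi*F_g\to\cG_g
\]
which is the pull-back of $\rho$ on $\pi$ and sends $z_i$ to the $i$-th coordinate. The images of the relators form a section $R$ of the pull-back of $\GG^{g+d}$, well defined up to homotopy relative to $\partial E$. A point of $\partial E$ at which $R=1$ is an extension of some $\rho_p$ to the presented group, so there is no such point.

\begin{definition}
The \emph{degree} $D_\rho$ of the presentation is the intersection number of $R$ with the unit section. In general it lies in $\Z/2$. If $Q$ is oriented, we count with signs and take the absolute value.
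\end{definition}

The intersection number is the pull-back by $R$ of the Thom class of the unit section, evaluated on $[E,\partial E]$. It does not change under a homotopy of $R$ which avoids $1$ over $\partial E$.

\begin{proposition}\label{P:inv}
Equivalent $\rho$-admissible presentations have the same degree.
\end{proposition}

\begin{proof}
A move (M1) composes $R$ with a fibrewise diffeomorphism of the pull-back of $\GG^{g+d}$ which fixes the unit section. In the case of conjugation by $u$, this diffeomorphism conjugates one coordinate by a representative of $\rho_g(u)$. The Thom class is preserved up to sign.

Let $\theta$ be an automorphism as in (M2). Representatives of $\rho_g(\theta z_1),\dots,\rho_g(\theta z_g)$ define a map $\Theta\colon(E,\partial E)\to(E,\partial E)$ covering the identity of $Q$. We have $\Theta^*\circ\rho_g=\rho_g\circ\theta$, since this holds on $\pi$ and on each $z_i$. So the move replaces $R$ by $R\circ\Theta$, and multiplies the intersection number by the degree of $\Theta$. The map associated with $\theta^{-1}$ is a homotopy inverse of $\Theta$ relative to $\partial E$, so this degree is $\pm1$.

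After a move (M3), the last relator cuts out $\GG^g\subset\GG^{g+1}$ transversally, and the other relators restrict there to $R$.
\end{proof}

\subsection{Computations on the solid torus}\label{SS:torus}

In this subsection $Q=D^2\times S^1$ and $\xi$ is trivial, so that sections are maps to the group $S^3$ of unit quaternions. We use angular coordinates $(\varphi,\psi)$ on $\partial Q=\partial D^2\times S^1$. If $a\in\cG$ and $\partial a$ avoids~$1$, let $\deg a\in\Z$ be the signed number of preimages of~$1$. The presentation $(\mu)$ then has $D_\rho=|\deg\rho(\mu)|$.

Every map $\partial Q\to S^3$ extends over $Q$, and by obstruction theory its extensions up to homotopy form a torsor under $H^3(Q,\partial Q)\cong\Z$. Conjugation preserves degrees. We therefore have the following facts.
\begin{itemize}\itemsep=0pt
\item Given a map $f\colon\partial Q\to S^3\setminus\{1\}$ and $k\in\Z$, there is a unique $a\in\cG$ with $\partial a=f$ and $\deg a=k$.
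\item The elements with boundary value $1$ are central. Hence a commutator $[x,y]$ depends only on $\partial x$ and $\partial y$.
\end{itemize}
Let $S^2\subset S^3$ be the sphere of purely imaginary unit quaternions, and let $C=\{\qj e^{\qi\theta}\}$ be its equator orthogonal to $\qi$.

\begin{lemma}\label{L:shift}
For one of the two orientations of $Q$ the following holds. If $a,x,y\in\cG$ satisfy
\[
\partial a=\qj e^{\qi\psi},\qquad \partial x=\qj,\qquad \partial y=\qj e^{\qi\varphi},
\]
then $b=a[x,y]$ satisfies $\partial b=\qj e^{\qi(\psi+2\varphi)}$ and $\deg b=\deg a+2$.
\end{lemma}

\begin{proof}
An imaginary unit quaternion $q$ has $q^{-1}=-q$. So $\partial[x,y]=(\qj\cdot\qj e^{\qi\varphi})^2=e^{2\qi\varphi}$, which gives $\partial b$.

Let $\omega=-\frac1{12\pi^2}\Re\bigl((q^{-1}dq)^3\bigr)$ be the invariant volume form of total volume one on $S^3$. For a smooth map $u\colon Q\to S^3$ put $I(u)=\int_Qu^*\omega$. If $\partial u$ takes values in $C$, then $I(u)=\deg u$. Indeed $\partial u$ then has an extension $u_0$ with values in a hemisphere of $S^2$, for which both numbers vanish. Moreover $I(u)-I(u_0)$ and $\deg u-\deg u_0$ both equal the degree of the map defined by $u$ and $u_0$ on the double of $Q$.

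Expanding the cube and using the Maurer--Cartan equations gives the Polyakov--Wiegmann formula
\[
I(uv)=I(u)+I(v)+\frac1{4\pi^2}\int_{\partial Q}\Re\bigl(u^{-1}du\wedge dv\,v^{-1}\bigr).
\]
Apply it to $u=a$ and $v=[x,y]$. To compute the commutator we may take $x$ constant and let $y$ factor through $D^2$, so $I(v)=0$. On the boundary, $u^{-1}du=\qi\,d\psi$ and $dv\,v^{-1}=2\qi\,d\varphi$. The last term is therefore $\pm2$, with a sign that depends only on the orientation of $Q$.
\end{proof}

We fix this orientation. The next lemma makes elements conjugate inside the subgroup that they generate with a few others.

\begin{lemma}\label{L:chain}
Let $c,c'\in\cG$ have the same degree and have boundary values in $C$. Then there are $c=c_0,c_1,c_2,c_3,c_4=c'$ in $\cG$ such that
\begin{equation}\label{E:chain}
c_{k+1}=w_k\,c_k\,w_k^{-1},\qquad\text{where } w_k=c_k^{-1}c_{k+1},\quad 0\le k\le3.
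\end{equation}
\end{lemma}

\begin{proof}
Let $p,q\in S^2$ have inner product $-\frac12$. Then $pqp^{-1}=-p-q=qpq^{-1}$, so $q=wpw^{-1}$ with $w=p^{-1}q$. For $p\in C$, the quaternion $p^\sharp=-\frac12(p+\qi)+\frac1{\sqrt2}\,\qi p$ lies in $S^2$ and has inner product $-\frac12$ with both $p$ and $\qi$. Let $c_1,c_2,c_3$ have boundary values $(\partial c)^\sharp$, $\qi$, $(\partial c')^\sharp$ and the same degree as $c$. The two sides of \eqref{E:chain} then have the same boundary value and the same degree, so they are equal.
\end{proof}

\subsection{Normal closures}

We return to general $Q$ and $\xi$. Let $\cG^0\subset\cG$ be the subgroup represented by sections which are homotopic to $1$, with no condition on the boundary. This subsection is used only for Theorem~\ref{T:B}.

\begin{lemma}\label{L:perfect}
Let $a=(a_1,\dots,a_n)$ and $b=(b_1,\dots,b_n)$ be tuples in $\cG$. Suppose that at each point of $\partial Q$ some $a_k$ and some $b_l$ differ from $\pm1$. Then $\cG^0\subset[\ncl a,\ncl b]$.
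\end{lemma}

\begin{proof}
For $U\subset Q$ open, let $\cG_U$ be generated by the classes of $\exp(v)$, where $v$ is a section of $\xi$ with compact support in $U$. Suppose that a section $c$ of $\GG$ differs from $\pm1$ at a point $p$. We claim that
\begin{equation}\label{E:local}
\cG_U\subset[\cG_U,\ncl c]\subset\ncl c
\end{equation}
for every small enough neighbourhood $U$ of $p$. Choose a conjugate $c'$ of $c$ such that the rotations $\operatorname{Ad}c$ and $\operatorname{Ad}c'$ are non-trivial and have different axes on $\overline U$. In each fibre over $\overline U$, the map $(u,u')\mapsto[u,c][u',c']$ is a submersion at $(1,1)$. Indeed the image of its differential is the sum of the planes orthogonal to the two axes. By the implicit function theorem with parameters, it has a continuous local right inverse sending $1$ to $(1,1)$. Hence for small $v$ we can write $\exp(v)=[u,c][u',c']$, with $u,u'$ close to $1$ and supported in the support of $v$. Since $\exp(v)=\exp(v/M)^M$, the claim follows.

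Apply \eqref{E:local} to representatives of $a_k$ and $b_l$. We obtain finitely many open sets $U$ covering $\partial Q$ such that $\cG_U\subset\ncl a$ and $\cG_U\subset[\cG_U,\ncl b]$. Thus $\cG_U\subset[\ncl a,\ncl b]$.

It remains to see that these subgroups generate $\cG^0$. Let $s_t$ be a homotopy of sections with $s_0=1$. Let $\lambda\colon Q\to[0,1]$ equal $1$ on $\partial Q$ and be supported in the union of the sets $U$. Then $s_1$ is homotopic relative to $\partial Q$ to the section $q\mapsto s_{\lambda(q)}(q)$. Subdividing the homotopy, we write this section as a product of sections $\exp(v)$ with $v$ supported in the support of $\lambda$. A partition of unity writes each of them as a product of elements of the $\cG_U$.
\end{proof}

\section{Presentations of cobordisms}

Let $Y$ be a closed connected 3-manifold and $\pi=\pi_1(Y)$. We consider connected cobordisms obtained by attaching handles to $Y\times[0,1]$ in order of index. By \emph{handle moves} we mean isotopies of attaching maps, slides, and births and deaths of cancelling pairs of any index, see \cite[Section~4.2]{GS}.

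The union of $Y\times[0,1]$ with the 0- and 1-handles has fundamental group $\pi*F_g$. The identification is well defined up to an automorphism which is the identity on $\pi$. The attaching circles of the 2-handles give relators, up to order, inversion and conjugation. So a handle decomposition determines an equivalence class of presentations over $\pi$.

\begin{lemma}\label{L:moves}
Suppose that two decompositions with handles of index at most $2$ are related by handle moves, with at most $m$ handles of index $3$ at every stage. Then their presentations become equivalent after adding $m$ trivial relators to each. In particular, $2$-equivalent decompositions have equivalent presentations.
\end{lemma}

\begin{proof}
At a stage with $h_3$ handles of index 3 and $h_4$ of index 4, add $m-h_3+h_4\ge0$ trivial relators to the presentation. We check that the equivalence class of the result does not change.

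Moves on the 0- and 1-handles act by (M2). Isotopies and slides of 2-handles act by (M1). The birth of a $1/2$ pair acts by (M3), up to (M1) and (M2). Isotopies and slides of 3-handles, and $3/4$ pairs, change nothing.

Finally, suppose that a 3-handle cancels a 2-handle. Its attaching sphere shows that the attaching circle of this 2-handle is null-homotopic in the union of the other handles of index at most 2. So the corresponding relator is a product of conjugates of the others and their inverses, and moves (M1) make it trivial. After the cancellation it is counted among the added trivial relators.
\end{proof}

We also need a version for framed links, in which the 3-handles are not recorded.

\begin{lemma}\label{L:links}
Let $K$ and $K'$ be stably equivalent framed knots. Let $\pi,\pi'$ be the fundamental groups of the surgered manifolds, and let $\mu\in\pi$, $\mu'\in\pi'$ be meridians. Assume that $\pi$ and $\pi'$ are freely indecomposable and not cyclic. Then there is an isomorphism $\theta\colon\pi\to\pi'$ such that $(\theta\mu)$ and $(\mu')$ are equivalent over $\pi'$.
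\end{lemma}

\begin{proof}
We may add all unknots first and remove them last. So for some $g$, the split unions of $K$ and of $K'$ with a 0-framed unlink of $g$ components are related by slides. A slide induces a diffeomorphism of the surgered manifolds, and slides the dual 2-handles. Hence it changes the tuple of meridians by moves (M1). We obtain an isomorphism $\Phi\colon\pi*F_g\to\pi'*F_g$ which carries $(\mu,z_1,\dots,z_g)$ to a tuple related to $(\mu',z_1,\dots,z_g)$ by (M1). By the Kurosh subgroup theorem, we can compose $\Phi$ with an inner automorphism so that $\Phi(\pi)=\pi'$. Let $\theta=\Phi|_\pi$. Then $\Phi\circ(\theta*{\rm id})^{-1}$ is a move (M2) over $\pi'$, and the lemma follows.
\end{proof}

\section{The clasp construction}\label{S:clasp}

\subsection{Tangles, discs and bands}

A \emph{clasp tangle} in $S^2\times[0,1]$ consists of two vertical arcs and some number $q\ge0$ of clasps, see Figure~\ref{F:clasp}. The $k$-th clasp lies in its own cylinder $D_k\times[0,1]$, where $D_k\subset S^2$ is a disc. It consists of a \emph{lower arc} with both ends on $S^2\times\{0\}$, hooked once to an \emph{upper arc} with both ends on $S^2\times\{1\}$.

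\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.9]
\draw[gray,dashed] (-0.6,0)--(5,0) node[right,black]{$S^-$};
\draw[gray,dashed] (-0.6,2.4)--(5,2.4) node[right,black]{$S^+$};
\draw[thick,red] (0,0)--(0,2.4) node[midway,left]{$b$};
\draw[thick,blue] (1,0)--(1,2.4) node[midway,left]{$a$};
\draw[thick,blue] (2.2,0) .. controls (2.2,2.2) and (4.2,2.2) .. (4.2,0);
\draw[line width=5pt,white] (2.2,2.35) .. controls (2.2,0.2) and (4.2,0.2) .. (4.2,2.35);
\draw[thick,red] (2.2,2.4) .. controls (2.2,0.2) and (4.2,0.2) .. (4.2,2.4);
\begin{scope}
\clip (3.5,0.7) rectangle (4.4,1.6);
\draw[line width=5pt,white] (2.2,0) .. controls (2.2,2.2) and (4.2,2.2) .. (4.2,0);
\draw[thick,blue] (2.2,0) .. controls (2.2,2.2) and (4.2,2.2) .. (4.2,0);
\end{scope}
\node[blue] at (4.5,0.35){$x$};
\node[red] at (4.5,2.05){$y$};
\end{tikzpicture}
\caption{The clasp tangle with one clasp. The red arcs meet $S^-$ once, and the blue arcs meet $S^+$ once.}\label{F:clasp}
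\end{figure}

By the Wirtinger presentation, the complement of the $k$-th clasp in its cylinder has free fundamental group. It is generated by meridians $x_k$ and $y_k$ of the lower and upper arcs, and $\partial D_k$ represents $[x_k,y_k]$. Hence the complement of the tangle has free fundamental group on $a,x_1,y_1,\dots,x_q,y_q$. Here $a$ is a meridian of the first vertical arc, and a meridian of the second one is
\begin{equation}\label{E:clasp}
b=a\,[x_1,y_1]\cdots[x_q,y_q],
\end{equation}
for suitable orientations and base paths.

Take clasp tangles $T_1,\dots,T_n$ and an integer $r\ge0$. Let $Z$ be the boundary connected sum of the following pieces:
\begin{itemize}\itemsep=0pt
\item $n$ copies of $S^2\times[0,1]\times[-1,1]$, the $i$-th containing the discs $T_i\times[-1,1]$;
\item $r$ copies of $S^1\times B^3$;
\item a 4-ball containing some number of trivial discs.
\end{itemize}
Let $N_i$ be the face $S^2\times[0,1]\times\{1\}$ of the $i$-th copy, and let $S_i^-$ and $S_i^+$ be its boundary spheres at heights $0$ and $1$. The sums are made away from the discs and from the $N_i$. The complement of the discs in $Z$ has free fundamental group $\Pi$. A basis consists of the generators for each tangle, the $r$ new loops, and the meridians of the trivial discs. We name each disc after its meridian.

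Now join the discs by disjoint bands in $\partial Z$, pushed into the interior, in the pattern of a forest. The result is again a disjoint union of discs, which we call $\Delta$. A band between discs with meridians $c$ and $c'$ adds a 2-handle to the exterior \cite[Section~6.2]{GS}, with relation
\begin{equation}\label{E:band}
c'=w\,c^{\pm1}w^{-1}.
\end{equation}
The element $w\in\Pi$ is determined by the core of the band, and the sign by its twisting. Both can be prescribed arbitrarily \emph{with bands that avoid all the $N_i$}. Indeed $\partial Z\setminus\bigcup N_i$ is connected and contains the opposite faces $S^2\times[0,1]\times\{-1\}$, so the complement of the discs in it carries all of $\Pi$. We always choose such bands.

Let $V$ be the exterior of $\Delta$ in $Z$, and let $L=\partial\Delta\subset\partial Z$, framed by $\Delta$. Then $\partial V$ is the result of surgery on $L$, and $\pi_1(V)$ is the quotient of $\Pi$ by the relations \eqref{E:band}.

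\subsection{Cancelling the 1-handles}

Let $Y'$ be the connected sum of $r$ copies of $S^1\times S^2$, so that $Y'=S^3$ when $r=0$. We identify $\partial Z$ with the outgoing boundary of $Y'\times[0,1]$ with $n$ handles of index 1 attached, in such a way that $N_i$ is the side of the $i$-th handle. Either of the spheres $S_i^\pm$ can serve as the belt sphere of this handle. Attaching 2-handles along $L$ gives a cobordism $X$ from $Y'$ to $\partial V$.

\begin{lemma}\label{L:cancel}
Suppose given signs $\epsilon_1,\dots,\epsilon_n$, distinct components $L^1,\dots,L^n$ of $L$, and an ordering of $\{1,\dots,n\}$. Assume that $L^i$ meets $S_i^{\epsilon_i}$ in one point, and is disjoint from $S_l^{\epsilon_l}$ whenever $l$ comes after $i$. Then $X$, turned upside down, has a handle decomposition with only $2$-handles. They are attached along meridians of the components of $L$ other than $L^1,\dots,L^n$.
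\end{lemma}

\begin{proof}
Treat the indices in the given order. At step $i$, slide the other 2-handles over the handle attached along $L^i$ until they miss $S_i^{\epsilon_i}$, and then cancel this handle against the $i$-th 1-handle. The slides do not change the intersections with the later spheres, so the process can be continued.

Sliding a handle $h$ over a handle $h'$ changes the belt circle of $h'$ only. No handle is ever slid over one of the surviving handles. Their belt circles in $\partial V$ are therefore still the meridians of the corresponding components of $L$. These belt circles are the attaching circles of the dual handles.
\end{proof}

\section{Knots with the same trace}

In this section we prove Theorem~\ref{T:A}. We take $\cG$ as in Section~\ref{SS:torus}.

\subsection{The link and the representation}

Apply Section~\ref{S:clasp} with $r=0$ and with $n$ tangles, each having one clasp. The discs coming from $T_i$ are $a_i,b_i,x_i,y_i$, with $b_i=a_i[x_i,y_i]$. Define $\rho(a_i),\rho(x_i),\rho(y_i)\in\cG$ by the first three columns of the following table. Lemma~\ref{L:shift} gives the fourth.
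\[
\begin{array}{c|cccc}
 & a_i & x_i & y_i & b_i\\ \hline
\text{boundary value}\rule{0pt}{2.6ex} & \qj e^{\qi\psi} & \qj & \qj e^{\qi\varphi} & \qj e^{\qi(\psi+2\varphi)}\\
\text{degree} & 2(i-1) & 2(i-1) & 2i & 2i
\end{array}
\]
For $0\le j\le n$, the discs of degree $2j$ are $b_j$, $y_j$, $a_{j+1}$, $x_{j+1}$, where those with index $0$ or $n+1$ are omitted. We join them in a row into a single disc $\Delta_j$, as follows.

For each consecutive pair $c,c'$ in the row, introduce three trivial discs. Let $\rho$ send their meridians to the three intermediate elements which Lemma~\ref{L:chain} provides for $\rho(c)$ and $\rho(c')$. Then attach four bands whose relations \eqref{E:band} are the relations \eqref{E:chain}. All band relations are satisfied in $\cG$, so $\rho$ descends to a homomorphism $\pi_1(V)\to\cG$. The link $L$ has components $L_j=\partial\Delta_j$ for $0\le j\le n$. A meridian $\mu_j$ of $L_j$ satisfies
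\begin{equation}\label{E:deg}
\partial\rho(\mu_j)\text{ takes values in }S^2,\qquad |\deg\rho(\mu_j)|=2j.
\end{equation}

To control symmetries we make one more modification. Tie a hyperbolic knot $J_j$ into each component $L_j$, inside a small ball disjoint from the $N_i$, keeping the framing. The knots $J_j$ are specified in Lemma~\ref{L:rigid}. From now on $L$ and $X$ denote the modified link and cobordism, and $Y$ is the result of surgery on $L$. Thus
\[
Y=M\cup E(J_0)\cup\dots\cup E(J_n),
\]
where $M$ is the exterior of the curves $\mu_j$ in $\partial V$, and the meridian of the knot exterior $E(J_j)$ is $\mu_j$. Collapsing each $E(J_j)$ to a solid torus gives a map $Y\to\partial V$ which is surjective on fundamental groups. By composition we obtain
\[
\rho\colon\ \pi=\pi_1(Y)\to\cG.
\]
It still satisfies \eqref{E:deg}. Its image is not abelian, since $\partial\rho[x_1,y_1]\neq1$, while the image of each $\pi_1E(J_j)$ is cyclic.

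\subsection{The cobordisms}

The component $L_j$ meets $N_i$ only when $i=j$ or $i=j+1$. Moreover $L_{i-1}$ meets $S_i^+$ once, and $L_i$ meets $S_i^-$ once. Fix $j$, and apply Lemma~\ref{L:cancel} with
\[
(\epsilon_i,L^i)=(+,L_{i-1})\ \text{ for } i\le j,\qquad (\epsilon_i,L^i)=(-,L_i)\ \text{ for } i>j,
\]
in the order $1,2,\dots,j,n,n-1,\dots,j+1$. Only the handle attached along $L_j$ survives. So $X$, turned upside down, is diffeomorphic relative to $Y$ to a cobordism $W_j$ from $Y$ to $S^3$ which consists of one 2-handle attached along $\mu_j$. This proves part~1 of Theorem~\ref{T:A}.

In the original direction, $B^4\cup X$ is the trace of a framed knot $K_j\subset S^3$. Its surgery is $Y$, and its meridian is $\mu_j$. The relations \eqref{E:clasp} and \eqref{E:chain} allow us to send all the meridians to $1\in\Z$. So $H_1(Y)$ surjects onto $\Z$, and the framing of $K_j$ is $0$. Since $\pi$ is not abelian, $K_j$ is not the unknot, and $Y$ is irreducible by Gabai's theorem \cite{Ga}. In particular $Y$ is Haken, and $\pi$ is freely indecomposable.

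\begin{lemma}\label{L:rigid}
The knots $J_j$ can be chosen so that every automorphism of $\pi$ sends each $\mu_j$ to a conjugate of $\mu_j^{\pm1}$.
\end{lemma}

\begin{proof}
For any choice of hyperbolic knots, the torus $\partial E(J_j)$ is incompressible in $Y$. Otherwise, by irreducibility, it would lie in a ball or bound a solid torus. The first is impossible because $\rho(\mu_j)\ne1$. In the second case the solid torus would be the complement of $E(J_j)$, so $\pi_1E(J_j)$ would surject onto $\pi$ and the image of $\rho$ would be cyclic.

It follows that the pieces of the JSJ decomposition of $Y$ are the $E(J_j)$ together with the pieces of $M$. The manifold $M$ does not depend on the $J_j$. Choose these knots so that their volumes are distinct, and larger than the volume of every hyperbolic piece of $M$.

By Waldhausen's theorem \cite{Wa}, an automorphism of $\pi$ is induced, up to conjugation, by a homeomorphism of $Y$. By uniqueness of the JSJ decomposition \cite{JS} and Mostow rigidity, we may assume that this homeomorphism preserves each $E(J_j)$. It then preserves the meridian of $J_j$ up to sign, by the theorem of Gordon and Luecke \cite{GL}.
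\end{proof}

\begin{proof}[End of the proof of Theorem~$\ref{T:A}$]
The presentation of $W_j$ is $(\mu_j)$. By \eqref{E:deg}, it is $\rho$-admissible and has degree $2j$. By Lemma~\ref{L:rigid}, the presentation $(\theta\mu_j)$ is equivalent to $(\mu_j)$ for every automorphism $\theta$ of $\pi$. So Proposition~\ref{P:inv} shows that $(\theta\mu_i)$ and $(\mu_j)$ are never equivalent when $i\ne j$. Part~2 now follows from Lemma~\ref{L:moves} with $m=0$, and part~3 follows from Lemma~\ref{L:links}.
\end{proof}

\section{Deformations which need many 3-handles}

In this section we prove Theorem~\ref{T:B}. We first show that the clasp construction realizes any two tuples satisfying a commutator condition.

\begin{proposition}\label{P:real}
Let $\Gamma$ be a group, and let $\alpha,\beta\in\Gamma^n$ satisfy $\alpha_i^{-1}\beta_i\in[\ncl\alpha,\ncl\beta]$ for all $i$. Then there are a closed connected $3$-manifold $Y$, a homomorphism $\rho\colon\pi_1(Y)\to\Gamma$, and a cobordism from $Y$ with two decompositions, each consisting of $n$ handles of index $2$. The attaching circles are sent by $\rho$ to $\alpha$ in the first decomposition and to $\beta$ in the second, up to conjugation and inversion. The two decompositions are related by handle moves with at most $n$ handles of index $3$.
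\end{proposition}

\begin{proof}
The group $[\ncl\alpha,\ncl\beta]$ is generated, as a monoid, by commutators $[X,X']$ in which $X$ is conjugate to some $\alpha_l^{\pm1}$ and $X'$ is conjugate to some $\beta_{l'}^{\pm1}$. This uses the identity $[X,X']^{-1}=[X'XX'^{-1},X'^{-1}]$. So we can write
\[
\beta_i=\alpha_i\,[X_{i1},X'_{i1}]\cdots[X_{iq_i},X'_{iq_i}]
\]
with commutators of this kind.

Let $T_i$ be the tangle with $q_i$ clasps. Send its generators $a_i$, $x_{ik}$, $y_{ik}$ to $\alpha_i$, $X_{ik}$, $X'_{ik}$. By \eqref{E:clasp}, $b_i$ is sent to $\beta_i$. Take $r=2\sum q_i$ and no trivial discs, so that there is one new loop for each lower arc and each upper arc. If $X_{ik}=\gamma\alpha_l^{\pm1}\gamma^{-1}$, send the corresponding loop $u$ to $\gamma$, and join $x_{ik}$ to $a_l$ by a band with relation $x_{ik}=ua_l^{\pm1}u^{-1}$. Join each $y_{ik}$ to the appropriate $b_{l'}$ in the same way. This defines $\rho$ on $\pi_1(V)$, and hence on the fundamental group of $Y=\partial V$.

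The link $L$ has components $A_1,\dots,A_n$ and $B_1,\dots,B_n$, whose meridians are the $a_i$ and the $b_i$. Apart from one vertical arc, $B_i$ meets the faces $N_l$ only in upper arcs. So it meets $S_i^-$ once and misses the other $S_l^-$. Similarly $A_i$ meets $S_i^+$ once and misses the other $S_l^+$. Lemma~\ref{L:cancel}, applied first to the $B_i$ and then to the $A_i$, gives the two decompositions of $X$ turned upside down. Both are obtained by slides and cancellations from the dual of the original decomposition of $X$, which has $n$ handles of index 3.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{T:B}$]
Let $n=m+1$ and $B=\R P^{2m}\times\R P^m$. Let $\ell$ and $\ell'$ be the tautological line bundles of the two factors, with first Stiefel--Whitney classes $e$ and $e'$. The bundle $\xi=\ell\oplus\ell'\oplus(\ell\otimes\ell')$ is orientable, and
\begin{equation}\label{E:w3}
w_3(\xi)^m=\bigl(ee'(e+e')\bigr)^m=e^{2m}e'^m\ne0\in H^{3m}(B;\Z/2).
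\end{equation}
Let $Q$ be the unit disc bundle of $\xi^{\oplus n}$, and pull $\xi$ back to $Q$. The manifold $Q$ has dimension $3(n+m)$, so it can be used for presentations of excess $n+m$.

Since $3n>\dim B$, the bundle $\xi^{\oplus n}$ has a section $(\sigma_1,\dots,\sigma_n)$ of length one over $B$. For a point $v=(v_1,\dots,v_n)$ of $Q$ lying over $p\in B$, put
\[
\alpha_i(v)=\exp\bigl(\sigma_i(p)\bigr),\qquad \beta_i(v)=\exp(v_i).
\]
These sections define elements of $\cG^0\subset\cG(Q,\xi)$. At each point of $\partial Q$, some $\alpha_k$ and some $\beta_l$ differ from $\pm1$. By Lemma~\ref{L:perfect}, $\alpha_i^{-1}\beta_i\in[\ncl\alpha,\ncl\beta]$ for all $i$. Proposition~\ref{P:real} now gives $Y$, a homomorphism $\rho\colon\pi_1(Y)\to\cG(Q,\xi)$, and two decompositions which are related using at most $m+1$ handles of index 3.

Add $m$ trivial relators to each of the two presentations. Both are $\rho$-admissible. Up to moves (M1), their sections $R$ are
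\[
(\alpha_1,\dots,\alpha_n,1,\dots,1)\qquad\text{and}\qquad(\beta_1,\dots,\beta_n,1,\dots,1).
\]
The first never meets the unit section, so its degree is $0$. In the second, the tuple $\beta$ equals $1$ exactly along the zero section $B\subset Q$, and it does so transversally. Perturb the last $m$ entries to $\exp(s_1),\dots,\exp(s_m)$, where the $s_k$ are small generic sections of $\xi$. This homotopy avoids the unit section over $\partial Q$, because $\beta$ does. The intersection points are then the common zeros of $s_1,\dots,s_m$ on $B$. Their number is odd by \eqref{E:w3}, so the degree is $1\in\Z/2$.

By Proposition~\ref{P:inv} the two presentations are not equivalent. By Lemma~\ref{L:moves} the two decompositions are not related by handle moves with at most $m$ handles of index 3.
\end{proof}

\section{Relations with other works}\label{S:rel}

\subsection{Partially defined TQFTs}

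In the conventions of \cite{CGHP}, the maps which exist without a non-degeneracy hypothesis are those of the 2-, 3- and 4-handles. The knots $K_j$ thus give linear maps from the admissible skein module of $S^3$ to that of $Y$. When the category is chromatic non-degenerate these maps agree, because the theory extends to 1-handles and is then invariant under diffeomorphisms. Theorem~\ref{T:A} shows that this agreement is not a consequence of the relations among handles of index 2, 3 and 4. In particular, invariance under diffeomorphisms is an additional property of a partially defined theory. We do not claim that skein invariants distinguish the $K_j$.

\subsection{Stable equivalence of framed links}

The stable form of the generalized Property~R conjecture asserts that a framed link of $k$ components whose surgery is $\#^kS^1\times S^2$ is stably equivalent to an unlink. The weak form also allows cancelling Hopf pairs, that is, $1/2$ pairs. See \cite{GST,MSZ}, and \cite{LOZ} for a recent counterexample to a homological generalization of the conjecture.

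Our knots $K_j$ and $K_{j+1}$ are related by slides and a single $1/2$ pair: both arise from the decomposition of $X$ in which all the 1-handles except the $(j+1)$-st have been cancelled. So for general framed links the weak relation is strictly coarser than the stable one. Equivalently, 2-equivalence is not preserved by turning cobordisms upside down.

\subsection{The empty incoming boundary}

One can fill in $Y$ by a 2-handlebody, and obtain diffeomorphic 2-handlebodies with empty incoming boundary. Proposition~\ref{P:inv} says nothing about these, because the handles of the filling may then take part in the slides. Nor does it apply to the generalized Property~R conjecture, since in that case the relevant presentations are over the trivial group and none of them is admissible. Both problems are left open here.

\begin{thebibliography}{99}\small\itemsep=0pt

\bibitem{Ak} Akbulut S., On 2-dimensional homology classes of 4-manifolds, \emph{Math. Proc. Cambridge Philos. Soc.} \textbf{82} (1977), 99--106.

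\bibitem{AC} Andrews J.J., Curtis M.L., Free groups and handlebodies, \emph{Proc. Amer. Math. Soc.} \textbf{16} (1965), 192--195.

\bibitem{BD} Beliakova A., De Renzi M., Kerler--Lyubashenko functors on 4-dimensional 2-handlebodies, arXiv:2105.02789.

\bibitem{BM} Bobtcheva I., Messia M.G., HKR-type invariants of 4-thickenings of 2-dimensional CW complexes, \emph{Algebr. Geom. Topol.} \textbf{3} (2003), 33--87.

\bibitem{BP} Bobtcheva I., Piergallini R., On 4-dimensional 2-handlebodies and 3-manifolds, \emph{J. Knot Theory Ramifications} \textbf{21} (2012), 1250110.

\bibitem{Br} Brakes W.R., Manifolds with multiple knot-surgery descriptions, \emph{Math. Proc. Cambridge Philos. Soc.} \textbf{87} (1980), 443--448.

\bibitem{CGHP} Costantino F., Geer N., Ha\"ioun B., Patureau-Mirand B., Skein (3+1)-TQFTs from non-semisimple ribbon categories, \emph{SIGMA} \textbf{22} (2026), 034, arXiv:2306.03225.

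\bibitem{Ga} Gabai D., Foliations and the topology of 3-manifolds. III, \emph{J. Differential Geom.} \textbf{26} (1987), 479--536.

\bibitem{GR} Gerstenhaber M., Rothaus O.S., The solution of sets of equations in groups, \emph{Proc. Nat. Acad. Sci. USA} \textbf{48} (1962), 1531--1533.

\bibitem{Go} Gompf R.E., Killing the Akbulut--Kirby 4-sphere, with relevance to the Andrews--Curtis and Schoenflies problems, \emph{Topology} \textbf{30} (1991), 97--115.

\bibitem{GST} Gompf R.E., Scharlemann M., Thompson A., Fibered knots and potential counterexamples to the Property 2R and slice-ribbon conjectures, \emph{Geom. Topol.} \textbf{14} (2010), 2305--2347.

\bibitem{GS} Gompf R.E., Stipsicz A.I., \emph{4-manifolds and Kirby calculus}, Grad. Stud. Math., Vol.~20, Amer. Math. Soc., 1999.

\bibitem{GL} Gordon C.McA., Luecke J., Knots are determined by their complements, \emph{J. Amer. Math. Soc.} \textbf{2} (1989), 371--415.

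\bibitem{HTT} Hass J., Thompson A., Thurston W., Stabilization of Heegaard splittings, \emph{Geom. Topol.} \textbf{13} (2009), 2029--2050.

\bibitem{JS} Jaco W., Shalen P.B., Seifert fibered spaces in 3-manifolds, \emph{Mem. Amer. Math. Soc.} \textbf{21} (1979), no.~220.

\bibitem{Jo} Johnson D., Homomorphs of knot groups, \emph{Proc. Amer. Math. Soc.} \textbf{78} (1980), 135--138.

\bibitem{Li} Lickorish W.B.R., Shake-slice knots, in \emph{Topology of Low-Dimensional Manifolds}, Lecture Notes in Math., Vol.~722, Springer, 1979, 67--70.

\bibitem{LOZ} Lidman T., Oliveira-Smith T., Zupan A., A homological generalized Property R conjecture is false, arXiv:2603.05664.

\bibitem{Lu} Lurie J., On the classification of topological field theories, in \emph{Current Developments in Mathematics, 2008}, International Press, 2009, 129--280.

\bibitem{MSZ} Meier J., Schirmer T., Zupan A., Classification of trisections and the generalized property R conjecture, \emph{Proc. Amer. Math. Soc.} \textbf{144} (2016), 4983--4997.

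\bibitem{MP} Miller A.N., Piccirillo L., Knot traces and concordance, \emph{J. Topol.} \textbf{11} (2018), 201--220.

\bibitem{Pi} Piccirillo L., Shake genus and slice genus, \emph{Geom. Topol.} \textbf{23} (2019), 2665--2684.

\bibitem{PW} Polyakov A.M., Wiegmann P.B., Goldstone fields in two dimensions with multivalued actions, \emph{Phys. Lett. B} \textbf{141} (1984), 223--228.

\bibitem{Wa} Waldhausen F., On irreducible 3-manifolds which are sufficiently large, \emph{Ann. of Math.} \textbf{87} (1968), 56--88.

\end{thebibliography}

\end{document}
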